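\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=25mm, vmargin=20mm]{geometry}
\usepackage[colorlinks]{hyperref}

\title[Torsion and growth in topological full groups]{Torsion and growth in the topological full group of a minimal homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\inv}{^{-1}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\defbold}{\textbf}
\newcommand{\grp}[1]{\langle #1 \rangle}
\newcommand{\ol}[1]{\overline{#1}}
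\newcommand{\Fgp}[1]{\tau[#1]}

\begin{document}

\begin{abstract}
Let $(X,g)$ be a compact minimal system. We prove that every finitely generated subgroup $G$ of the topological full group $\Fgp{g}$ has subexponential growth or contains an infinite locally finite subgroup. In particular, no torsion-free group of exponential growth embeds in $\Fgp{g}$. For $G$ acting minimally, we improve `subexponential growth' to `virtually abelian' in two cases: when $G$ has an element of nonzero index, and when $G$ is not a torsion group and preserves arbitrarily large clopen partitions of $X$. We deduce that a torsion-free group generated by finitely many positive elements of $\Fgp{g}$ is virtually abelian.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(X,g)$ is a \defbold{compact minimal system}: $X$ is an infinite compact Hausdorff space and $g$ is a homeomorphism of $X$ all of whose orbits are dense. A homeomorphism $h$ belongs to the \defbold{topological full group} $\Fgp{g}$ if $hx = g^{c_h(x)}x$ for some continuous function $c_h: X \rightarrow \bZ$, the \defbold{cocycle} of $h$. For the Cantor space these groups determine the dynamics up to flip conjugacy \cite{GPS}, and K. Juschenko and N. Monod \cite{JM} proved that they are amenable, thereby obtaining the first infinite finitely generated simple amenable groups. We refer to \cite{Cor} for a survey.

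A basic problem is to decide which finitely generated groups occur inside $\Fgp{g}$. The supply of examples is rich. It includes the lamplighter group (H. Matui \cite{Mat}), the Grigorchuk groups (N. Matte Bon \cite{MB}) and simple groups of intermediate growth (V. Nekrashevych \cite{Nek}; see also \cite{BNZ}). All of these examples have a great deal of torsion, and one would like to know whether this is forced. That is known under solvability hypotheses. C. Reid \cite{Reid} showed that the infinite orbits of any $h \in \Fgp{g}$ carry a locally constant orientation, and used this to describe the actions of virtually polycyclic subgroups. The work of A. Le Boudec and Matte Bon \cite{LBMB} on growth of actions implies that finitely generated torsion-free solvable subgroups are virtually abelian; F. Dahmani, K. Fujiwara and V. Guirardel \cite{DFG2} had proved the same for groups of interval exchanges.

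Our main result shows that exponential growth alone forces torsion. It makes no algebraic assumption on the subgroup and no assumption on the system beyond minimality.

\begin{defn}
Given $G \le \Fgp{g}$ and $x \in X$, the \defbold{half-orbit stabilizer} $G_{[x]}$ is the setwise stabilizer in $G$ of $g^{\bN}x := \{g^ix \mid i \ge 0\}$. If $G$ is finitely generated, we write $B(n)$ for the ball of radius $n$ with respect to a fixed finite symmetric generating set, and put $\beta(G) := \lim_n \frac1n \log|B(n)|$. The growth of $G$ is \defbold{exponential} if $\beta(G) > 0$ and \defbold{subexponential} otherwise.
\end{defn}

Half-orbit stabilizers are always locally finite (Lemma~\ref{lem:locfin}).

\begin{thm}[See \S\ref{sec:growth}]\label{thm:growth}
Let $(X,g)$ be a compact minimal system and let $G$ be a finitely generated subgroup of $\Fgp{g}$. Then $G$ has subexponential growth or contains an infinite locally finite subgroup.

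More precisely, the points $x \in X$ such that
\[
\limsup_{n \rightarrow \infty} \frac1n \log |G_{[x]} \cap B(2n)| \ge \beta(G)
\]
form a dense $G_\delta$ set, of full measure for every $g$-invariant Radon probability measure.
\end{thm}

\begin{cor}\label{cor:torsionfree}
Let $G$ be a finitely generated torsion-free subgroup of $\Fgp{g}$. Then $G$ has subexponential growth. In particular $G$ has no free subsemigroup of rank two, and if $G$ is elementary amenable then it is virtually abelian.
\end{cor}

Both the minimality and the fact that we have a single homeomorphism are essential. The topological full group of a full shift contains all right-angled Artin groups \cite{Salo}, and that of a minimal $\bZ^2$-action can contain a nonabelian free group \cite{EM}.

The closest earlier argument that we know of is due to V. Krushkal \cite[\S4]{Kru}. For subshifts containing arbitrarily high powers of words, he bounds the number of cosets of $G_{[x]}$ that meet $B(n)$ by placing $x$ in the middle of a long periodic block. A general system has no such blocks. Instead we choose $x$ at random, and run along the geodesics of $G$ according to a measure of maximal entropy. By the ergodic theorem, the first few letters of the geodesic already predict, up to a small proportion of errors, which points will be carried past $x$ by the whole word. So the coset carries almost no entropy, although the group element carries a definite amount per letter.

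We next consider when a subgroup of subexponential growth must be virtually abelian. The examples above show that this is not automatic. Recall that the \defbold{index map} is a homomorphism $I: \Fgp{g} \rightarrow \bZ$ with $I(g)=1$, which measures the net flow of points along a $g$-orbit.

\begin{thm}[See \S\ref{sec:index}]\label{thm:index}
Let $G$ be a finitely generated subgroup of $\Fgp{g}$ that acts minimally on $X$, and suppose $I(G) \neq \{0\}$. Then either $G$ is virtually abelian, or $G$ has exponential growth and contains an infinite locally finite subgroup.
\end{thm}

The proof uses a random walk with drift. This idea appears in \cite[\S5]{JMMS}, where it gives exponential growth for nonabelian groups of interval exchanges containing an irrational rotation.

Following \cite{Reid}, call $h \in \Fgp{g}$ \defbold{positive} if $c_{h^n}(x) \rightarrow \pm\infty$ as $n \rightarrow \pm\infty$ for every $x$ not fixed by $h$. For groups generated by such elements, no minimality hypothesis on $G$ is needed.

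\begin{cor}\label{cor:positive}
A subgroup of $\Fgp{g}$ generated by finitely many positive elements is either virtually abelian, or has exponential growth and contains an infinite locally finite subgroup.
\end{cor}

The classical groups of intermediate growth act on rooted trees, and some groups of this kind are torsion-free. A group $G \le \Fgp{g}$ acts on a rooted tree of clopen subsets of $X$ whenever it preserves a sequence of finer and finer clopen partitions. Our last theorem shows that such actions produce no new torsion-free subgroups.

\begin{thm}[See \S\ref{sec:tree}]\label{thm:tree}
Let $G$ be a finitely generated subgroup of $\Fgp{g}$ that acts minimally on $X$ and has an element of infinite order. Suppose that there are $G$-invariant partitions of $X$ into arbitrarily many nonempty clopen sets. Then $G$ is virtually abelian or contains an infinite locally finite subgroup.
\end{thm}

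The proof uses the orientation of orbits to show that, unless $G$ is virtually abelian, the stabilizer of a small part contains a fragmentation of a dihedral action in the sense of \cite{Nek}. Elements of small support are then obtained from commutators involving a translation close to the identity, as in \cite{DFG1}.

\subsection*{Open questions}

We have not been able to prove that all finitely generated torsion-free subgroups are virtually abelian. By Corollary~\ref{cor:torsionfree} and its proof, what remains is the following.

\begin{qu}
Can $\Fgp{g}$ contain a torsion-free group of intermediate growth?
\end{qu}

By Theorems~\ref{thm:index} and~\ref{thm:tree}, an example acting minimally would lie in the kernel of the index map, and its invariant clopen partitions would have bounded size. Our method also says nothing about exceptional points of $X$.

\begin{qu}
If $G \le \Fgp{g}$ is finitely generated of exponential growth, is $G_{[x]}$ infinite for every $x \in X$?
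\end{qu}

\subsection*{Structure of the article}
Notation and some elementary reductions are collected in \S\ref{sec:prelim}. Theorems~\ref{thm:growth}, \ref{thm:index} and~\ref{thm:tree} are proved in \S\ref{sec:growth}, \S\ref{sec:index} and \S\ref{sec:tree} respectively. Of the preliminary results, only Lemma~\ref{lem:locfin} is needed for Theorem~\ref{thm:growth}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We call the orbits of $g$ \defbold{lines}. The point $g^ix$ is to the \defbold{right} of $x$ if $i>0$ and to the \defbold{left} if $i<0$, and we put $d(x,g^ix) := |i|$. Set $|h|_g := \max_x|c_h(x)|$. The cocycles satisfy $c_{hk}(x) = c_h(kx) + c_k(x)$. A nonempty clopen set $A$ meets every line with uniformly bounded gaps, and the first return map $g_A$ is a minimal homeomorphism of $A$.

When $G \le \Fgp{g}$ is finitely generated, $S$ denotes a finite symmetric generating set, $|h|$ is the word length, and $s \ge 1$ is an integer with $|\sigma|_g \le s$ for all $\sigma \in S$. The word $(\sigma_1,\dots,\sigma_n)$ \defbold{represents} $\sigma_n \cdots \sigma_1$, and its \defbold{path from $x$} is the sequence $x,\sigma_1x,\sigma_2\sigma_1x,\dots,\sigma_n\cdots\sigma_1x$.

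Measures on $X$ are Radon probability measures. A $g$-invariant measure has full support and is invariant under $\Fgp{g}$. We write $\Ent$ for the Shannon entropy of a random variable with finitely many values, and $\eta(t) := -t\log t - (1-t)\log(1-t)$.

\subsection{Orientation and the index map}

The index of $h \in \Fgp{g}$ is
\begin{equation}\label{eq:index}
I(h) = |h\inv g^{\bN}x \smallsetminus g^{\bN}x| - |g^{\bN}x \smallsetminus h\inv g^{\bN}x|,
\end{equation}
which does not depend on $x$ (see \cite[\S5]{Reid}). Integrating over $x$ with respect to any $g$-invariant measure $\mu$ gives the formula of \cite{GPS}:
\begin{equation}\label{eq:integral}
I(h) = \sum_{k \ge 1}\mu(c_h \ge k) - \sum_{k \ge 1}\mu(c_h \le -k) = \int c_h \, d\mu.
\end{equation}

\begin{thm}[{\cite[Theorems~1.2 and~1.7]{Reid}}]\label{thm:sign}
Let $h \in \Fgp{g}$. There is a partition $X = X_+ \sqcup X_- \sqcup X_\per$ into $h$-invariant clopen sets such that $h$ has finite order on $X_\per$, and as $n \rightarrow \pm\infty$ we have $c_{h^n}(x) \rightarrow \pm\infty$ for $x \in X_+$ and $c_{h^n}(x) \rightarrow \mp\infty$ for $x \in X_-$. On any line, $I(h)$ is the number of $h$-orbits in $X_+$ minus the number in $X_-$.
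\end{thm}

\subsection{Locally finite subgroups}

The next lemma is well known; part (ii) goes back to I. Putnam \cite{Put}.

\begin{lem}\label{lem:locfin}
Let $G \le \Fgp{g}$.
\begin{enumerate}[(i)]
\item If all orbits of $G$ are finite, then $G$ is locally finite.
\item The group $G_{[x]}$ is locally finite for every $x \in X$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $G$ is finitely generated. The size of the orbit $Gx$ is then determined by finitely many cocycle values, so it is locally constant in $x$, and hence bounded. A finitely generated group has only finitely many subgroups of bounded index, so the kernel of the action has finite index.

(ii) Let $T$ be a finite subset of $G_{[x]}$. Whether $T$ preserves $g^{\bN}y$ depends on finitely many values $c_h(g^iy)$, so $T$ preserves $g^{\bN}y$ for all $y$ in a neighbourhood of $x$. Every line meets this neighbourhood arbitrarily far to the left and to the right, and is thus divided into finite $T$-invariant intervals. Now apply (i) to $\grp{T}$.
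\end{proof}

\subsection{Reduction to groups that are transitive on lines}

The first part of the following lemma adapts the argument of \cite[Lemma~3.3]{Reid}.

\begin{lem}\label{lem:reduction}
Let $G \le \Fgp{g}$ be finitely generated.
\begin{enumerate}[(i)]
\item The union of the infinite $G$-orbits is a disjoint union of finitely many clopen $G$-minimal sets, and $G$ acts on its complement through a finite group.
\item Let $Y$ be one of these minimal sets, and suppose that some $a \in G$ has an infinite orbit in $Y$. Then there is a minimal homeomorphism $g'$ of $Y$, whose orbits are the $G$-orbits in $Y$, such that $G$ acts on $Y$ by elements of $\Fgp{g'}$. Moreover there is $m \ge 1$ such that for all $h \in G$, the element of $\Fgp{g}$ equal to $h$ on $Y$ and trivial elsewhere has index $m I'(h)$, where $I'$ is the index map of $(Y,g')$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The union $Z$ of the infinite orbits is closed, as in the proof of Lemma~\ref{lem:locfin}. Let $Y$ be a minimal nonempty closed $G$-invariant subset of $Z$. An orbit in $Y$ is infinite and is connected by steps of length at most $s$, so the closed set $\bigcup_{|i| \le s}g^iY$ contains half of a line. It is therefore all of $X$. Thus $Y$ has nonempty interior, and by minimality it is open. The complement in $Z$ of the union of all such $Y$ is closed and invariant and contains no minimal set, so it is empty. The conclusions follow from compactness and Lemma~\ref{lem:locfin}(i).

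(ii) By Theorem~\ref{thm:sign} the points with infinite $a$-orbit form an open set, so every $G$-orbit in $Y$ contains an infinite $a$-orbit and is unbounded on both sides. It follows that it meets any $s$ consecutive points of its line. Let $m(x)$ be the number of $G$-orbits in $Y \cap \grp{g}x$. For a finite interval $J \subseteq \bZ$ with $|J| \ge s$, the $G$-orbits divide $\{i \in J \mid g^ix \in Y\}$ into exactly $m(x)$ parts. At all points near $x$ this set is the same and the partition is at least as coarse. So $m(x)$ is upper semicontinuous and $g$-invariant, and hence equal to a constant $m$. Consequently the partition is locally constant in $x$.

For $y \in Y$ let $g'y$ be the first point of $Gy$ to the right of $y$. By the previous paragraph $g'$ is a homeomorphism, and each $h \in G$ has a continuous cocycle with respect to $g'$. The orbits of $g'$ are the $G$-orbits, so they are dense in $Y$. The last assertion follows by splitting the count \eqref{eq:index} among the $m$ orbits of $g'$ in a line.
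\end{proof}

\subsection{Point stabilizers}\label{sec:schreier}

Suppose $G \le \Fgp{g}$ is finitely generated and transitive on every line. By compactness there is $\ell$ such that every $x$ is sent to $gx$ by an element of $B(\ell)$. Given $x \in X$, choose $p_i \in G$ for $i \in \bZ$ such that
\[
p_0 = 1, \qquad p_ix = g^ix, \qquad |p_{i+1}p\inv_i| \le \ell.
\]
For $i \in \bZ$ and $\sigma \in S$ put $\gamma(i,\sigma) := p\inv_j\sigma p_i$, where $\sigma g^ix = g^jx$. These are the Schreier generators of the point stabilizer $G_x$. The conjugate $p_i\gamma(i,\sigma)p\inv_i$ fixes $g^ix$ and has length at most $\rho := \ell s+1$.

For an interval $J$ let $H_J := \grp{\gamma(i,\sigma) \mid i \in J, \sigma \in S}$. By telescoping, if the path of a word from $g^kx$ is closed and stays in $\{g^ix \mid i \in J\}$, then the word represents an element of $p_kH_Jp\inv_k$. In particular $G_x = H_{\bZ}$.

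\begin{lem}\label{lem:finitely_many}
Let $G \le \Fgp{g}$ be finitely generated. If there are only finitely many distinct point stabilizers $G_x$, then $G$ is virtually abelian.
\end{lem}

\begin{proof}
The intersection $N$ of the normalizers of the point stabilizers has finite index, so it is finitely generated. The group $N/N_x$ acts freely on $Nx$ by permutations of bounded displacement. It therefore has at most linear growth, and is virtually cyclic \cite{Jus}. Since the action on $X$ is faithful, $N$ embeds in the product of the finitely many groups $N/N_x$.
\end{proof}

\section{Subgroups of exponential growth}\label{sec:growth}

Let $G \le \Fgp{g}$ be finitely generated. Let $\theta$ be the shift on the space $S^\infty$ of sequences $\omega = (\omega_1,\omega_2,\dots)$ of generators, and put $Z_n(\omega) := \omega_n \cdots \omega_1$. Given a $\theta$-invariant probability measure $\nu$ on $S^\infty$, we regard $Z_n$ as a random element of $G$. We first note that $\nu$ can be chosen so that $Z_n$ has as much entropy as the growth of $G$ allows.

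\begin{lem}\label{lem:geodesics}
If $G$ has exponential growth, there is a $\theta$-invariant probability measure $\nu$ on $S^\infty$ such that $\Ent(Z_n) \ge \beta(G)n$ for all $n$.
\end{lem}

\begin{proof}
Order $S$, and call a word \defbold{normal} if it is lexicographically least among the shortest words representing the same element. Subwords of normal words are normal. The set $W_n$ of normal words of length $n$ is in bijection with $B(n) \smallsetminus B(n-1)$, so $\frac1n\log|W_n| \rightarrow \beta(G)$.

Let $\Omega \subseteq S^\infty$ be the subshift of sequences all of whose finite subwords are normal, and let $\Omega_m$ be its set of words of length $m$. By compactness, for each $m$ there is $r$ such that the first $m$ letters of any normal word of length $m+r$ form a word in $\Omega_m$. Hence $|W_{km+r}| \le |\Omega_m|^k|S|^r$ for all $k$, and so $|\Omega_m| \ge e^{\beta(G)m}$. Thus $\Omega$ has topological entropy at least $\beta(G)$.

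Let $\nu$ be a measure of maximal entropy on $\Omega$, which exists for every subshift (see \cite[Chapter~8]{Wal}). The entropy of $\nu$ is the infimum of $\frac1n\Ent(\omega_1,\dots,\omega_n)$. Distinct normal words represent distinct elements, so $\Ent(Z_n) = \Ent(\omega_1,\dots,\omega_n) \ge \beta(G)n$.
\end{proof}

In contrast, whatever $\nu$ is, the coset of $Z_n$ modulo a typical half-orbit stabilizer has sublinear entropy.

\begin{prop}\label{prop:entropy}
Let $\nu$ be any $\theta$-invariant probability measure on $S^\infty$ and let $\mu$ be a $g$-invariant measure on $X$. For $x \in X$, let $E_n(x)$ be the entropy of the random coset $G_{[x]}Z_n$. Then
\[
\lim_{n \rightarrow \infty}\frac1n\int E_n \, d\mu = 0.
\]
\end{prop}

\begin{proof}
Every generator preserves $\mu$, so the map $T(\omega,x) := (\theta\omega,\omega_1x)$ preserves $\nu \times \mu$. Put
\[
f_n(\omega,x) := \frac1n c_{Z_n(\omega)}(x).
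\]
The cocycle identity says that $f_n = \frac1n\sum_{k<n}f_1 \circ T^k$. By the ergodic theorem $f_n$ converges in $L^1(\nu \times \mu)$ to some function $f$, which need not be constant. Note that $|f_n| \le s$.

For $m,n \ge 1$ define
\[
A_{n,m}(\omega,x) := \{i \in \bZ \mid i + nf_m(\omega,g^ix) \ge 0\}.
\]
We have $i \in A_{n,n}(\omega,x)$ if and only if $Z_n(\omega)g^ix \in g^{\bN}x$. So for fixed $x$, the set $A_{n,n}$ determines $Z\inv_ng^{\bN}x$, and hence the coset $G_{[x]}Z_n$. On the other hand, for fixed $x$ the set $A_{n,m}$ depends only on $\omega_1,\dots,\omega_m$.

Let $\Delta(\omega,x)$ be the symmetric difference of $A_{n,n}(\omega,x)$ and $A_{n,m}(\omega,x)$. It is contained in $[-sn,sn]$, and by subadditivity of entropy,
\begin{equation}\label{eq:subadd}
E_n(x) \le m\log|S| + \sum_{|i| \le sn}\eta\big(\nu\{\omega \mid i \in \Delta(\omega,x)\}\big).
\end{equation}
Since $\mu$ is $g$-invariant, the $(\nu \times \mu)$-measure of the event $i \in \Delta$ is the measure of the set of $(\omega,x)$ for which exactly one of $i+nf_n(\omega,x)$ and $i + nf_m(\omega,x)$ is nonnegative. For given $(\omega,x)$, at most $n|f_n(\omega,x) - f_m(\omega,x)|+1$ integers $i$ have this property. Thus
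\[
\sum_{i}(\nu \times \mu)(i \in \Delta) \le n\|f_n - f_m\|_1 + 1.
\]
The function $\eta$ is concave, and increasing on $[0,\frac12]$. Integrating \eqref{eq:subadd} and applying Jensen's inequality, we find for all sufficiently large $m$ that
\[
\limsup_{n \rightarrow \infty}\frac1n\int E_n \, d\mu \le 2s\,\eta\left(\frac{\|f - f_m\|_1}{2s}\right).
\]
The right-hand side tends to $0$ as $m \rightarrow \infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We may assume $\beta(G)>0$. Take $\nu$ as in Lemma~\ref{lem:geodesics} and let $\mu$ be any $g$-invariant measure. If $h,k \in B(n)$ satisfy $G_{[x]}h = G_{[x]}k$, then $hk\inv \in G_{[x]} \cap B(2n)$. So once its coset is known, $Z_n$ has at most $|G_{[x]} \cap B(2n)|$ possible values, and
\[
\log|G_{[x]} \cap B(2n)| \ge \Ent(Z_n) - E_n(x) \ge \beta(G)n - E_n(x).
\]
By Proposition~\ref{prop:entropy}, $E_n/n$ tends to $0$ almost everywhere along a subsequence. This proves the inequality of the theorem for $\mu$-almost every $x$. The set where it holds is dense because $\mu$ has full support, and is a $G_\delta$ set because $|G_{[x]} \cap B(2n)|$ is locally constant in $x$. For any such $x$ the group $G_{[x]}$ is infinite, and it is locally finite by Lemma~\ref{lem:locfin}.
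\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsionfree}]
Only the last assertion needs comment. An elementary amenable group of subexponential growth is virtually nilpotent \cite{Chou}, as is any group of polynomial growth \cite{Gro}. A finitely generated virtually nilpotent group with a faithful action of linear growth is virtually abelian: indeed by \cite{LBMB}, otherwise every faithful action has growth at least $n^4$.
\end{proof}

\section{Subgroups of nonzero index}\label{sec:index}

In the next two lemmas, $G \le \Fgp{g}$ is finitely generated, of subexponential growth and transitive on every line, and $I(G) \neq \{0\}$. We assume $1 \in S$. Choose a probability distribution $p$ on $S$ with full support such that $\sum_\sigma p(\sigma)I(\sigma) > 0$, and let $Z_n = \omega_n \cdots \omega_1$, where now the $\omega_i$ are independent with law $p$.

We use the following standard consequence of the entropy theory of random walks \cite{KV}: for each $h \in G$, the laws of $hZ_n$ and of $Z_nh$ are at total variation distance $o(1)$ from the law of $Z_n$. To recall why, the difference $\Ent(Z_{n+1}) - \Ent(Z_n)$ is the mutual information of $Z_{n+1}$ with $\omega_1$, and also with $\omega_{n+1}$. It is nonincreasing, and tends to $0$ because $\Ent(Z_n) \le \log|B(n)| = o(n)$. By Pinsker's inequality, for every $\sigma \in S$, including $\sigma=1$, the laws of $Z_n\sigma$ and $\sigma Z_n$ are within $o(1)$ of the law of $Z_{n+1}$.

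\begin{lem}\label{lem:drift}
There is $D \in \bN$ such that for every $x \in X$, with probability greater than $\frac34$ we have $c_{Z_n}(x) \ge -D$ for all $n$.
\end{lem}

\begin{proof}
We claim that there is $m$ with $\bE c_{Z_m}(x) \ge 1$ for all $x$. If not, choose $x_m$ with $\bE c_{Z_m}(x_m) < 1$ for each $m$, and let $\lambda_m$ be the average of the laws of $Z_kx_m$ over $0 \le k < m$. Then
\[
\sum_{\sigma \in S} p(\sigma)\int c_\sigma \, d\lambda_m = \frac1m\bE c_{Z_m}(x_m) < \frac1m.
\]
A weak-$*$ cluster point $\lambda$ of $(\lambda_m)$ is $G$-invariant, by the asymptotic invariance just recalled. It is then $g$-invariant, since $g$ agrees locally with elements of $G$. Now \eqref{eq:integral} gives $\sum_\sigma p(\sigma)I(\sigma) \le 0$, a contradiction.

By the claim, $(c_{Z_{km}}(x) - k)_{k \ge 0}$ is a submartingale with increments bounded by $C := sm+1$. By Azuma's inequality, for $t>0$,
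\[
\bP(\exists k \ge 1: c_{Z_{km}}(x) \le -t) \le \sum_{k \ge 1}\exp\left(-\frac{(k+t)^2}{2kC^2}\right) \le \sum_{k \ge 1}\exp\left(-\frac{k+2t}{2C^2}\right).
\]
Choose an integer $t$ making this less than $\frac14$, and put $D := t+sm$.
\end{proof}

It follows that loops can be pushed to the right.

\begin{lem}\label{lem:push}
For every $h \in G$ there is $n$ such that whenever $hx=x$, the element $h$ is represented by a word whose path from $x$ stays in $\{g^ix \mid -D \le i \le sn\}$.
\end{lem}

\begin{proof}
Choose $n$ so that the laws of $Z_nh$ and $Z_n$ differ by less than $\frac14$ on every set. Let $A$ be the set of elements represented by a word whose path from $x$ stays in the given interval. Then $\bP(Z_n \in A) > \frac34$ by Lemma~\ref{lem:drift}, so $\bP(Z_nh \in A) > \frac12$. Hence there is $u \in A$ with $uh \in A$. The corresponding paths both end at $ux$. Following the path of $uh$ and then the path of $u$ backwards gives the required word.
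\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
By Theorem~\ref{thm:growth} it suffices to show that $G$ is virtually abelian if it has subexponential growth. An element of nonzero index has an infinite orbit, so by Lemma~\ref{lem:reduction}(ii) we may assume that $G$ is transitive on every line.

Fix $x \in X$ and use the notation of \S\ref{sec:schreier}. Given $i$ and $\sigma$, put $k := i+D+1$. The element $p_k\gamma(i,\sigma)p\inv_k$ fixes $g^kx$ and lies in the finite set $B(\rho + 2\ell(D+1))$. Applying Lemma~\ref{lem:push} at the point $g^kx$, we obtain a constant $L$, independent of $x$, $i$ and $\sigma$, such that
\[
\gamma(i,\sigma) \in H_{[i+1,i+L]}.
\]
The hypotheses are unchanged if we reverse the direction of the lines, so after increasing $L$ we also have $\gamma(i,\sigma) \in H_{[i-L,i-1]}$. By induction in both directions, $G_x = H_{[1,L]}$. This group is generated by elements of $B(\rho+2\ell L)$. So there are only finitely many point stabilizers, and Lemma~\ref{lem:finitely_many} applies.
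\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
Suppose that the subgroup $G$ has subexponential growth, and let $Y$ be one of the minimal sets of Lemma~\ref{lem:reduction}(i). Some positive generator $a$ acts nontrivially on $Y$. By Theorem~\ref{thm:sign}, the element equal to $a$ on $Y$ and trivial elsewhere has positive index. By Lemma~\ref{lem:reduction}(ii) and Theorem~\ref{thm:index}, $G$ acts on $Y$ through a virtually abelian group. Hence $G$ embeds in a finite product of virtually abelian groups. In the case of exponential growth we apply Theorem~\ref{thm:growth}.
\end{proof}

\section{Subgroups preserving arbitrarily large partitions}\label{sec:tree}

In this section $G$ satisfies the hypotheses of Theorem~\ref{thm:tree} and has no infinite locally finite subgroup; we must show that it is virtually abelian. An element of infinite order has an infinite orbit, so by Lemma~\ref{lem:reduction}(ii) we may assume that $G$ is transitive on every line.

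Fix $G$-invariant clopen partitions $\mc{P}_1,\mc{P}_2,\dots$ of $X$, each properly refining the previous one. The members of $\mc{P}_k$ are the \defbold{cells of level $k$}; they are permuted transitively by $G$. A \defbold{fibre} is the intersection of a decreasing sequence of cells, one of each level. The fibres partition $X$, each has infinitely many $G$-translates, and every neighbourhood of a fibre contains a cell containing that fibre. An element that sends some point of a cell or fibre into that same cell or fibre preserves it.

\subsection{Points in the same fibre}

Write $x \sim y$ if $x$ and $y$ lie in the same fibre and on the same line. If moreover $x \neq y$, we call them \defbold{partners}. Write $x \approx y$ if $x \sim y$ and $\sup_{h \in G}d(hx,hy) < \infty$. Both are $G$-invariant equivalence relations.

Every $\sim$-class has at most $2s$ points. Indeed, let $C$ be a finite subset of a class, lying in the fibre $F$. As $GF$ is infinite, there are $w_j \in B(j)$ for $j \ge 0$ such that the fibres $w_jF$ are distinct. The sets $w_0C,\dots,w_nC$ are disjoint, so $(n+1)|C| \le \mathrm{diam}(C) + 2sn+1$ for all $n$.

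\begin{lem}\label{lem:blocks}
It suffices to treat the case where $\approx$ is equality.
\end{lem}

\begin{proof}
Given $m$ and $R$, consider the set of $x$ for which at least $m$ points $y \sim x$ satisfy $\sup_hd(hx,hy) \le R$. It is closed and $G$-invariant, so it is empty or all of $X$. Thus all $\approx$-classes have the same size $m$, and a single $R$ bounds all the suprema. The sets $\{x \mid x \approx g^ix\}$ for $|i| \le R$ are therefore closed. Their indicator functions have constant sum $m$, so they are clopen.

Hence the set $\ol{X}$ of leftmost points of $\approx$-classes is clopen. Identifying $\ol{X}$ with the set of classes gives a homomorphism $G \rightarrow \Fgp{g_{\ol{X}}}$. Its kernel is locally finite by Lemma~\ref{lem:locfin}, and so is finite. The image satisfies all our hypotheses, with the partitions induced by the $\mc{P}_k$, and for the image the relation $\approx$ is equality. Finally, a finitely generated group is virtually abelian if its quotient by a finite normal subgroup is.
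\end{proof}

From now on we assume that $\approx$ is equality. The next lemma is where the orientation of orbits is used.

\begin{lem}\label{lem:reflection}
Every point has at most one partner. If some point of a fibre $F$ has a partner, then there is $r_F \in G$ that preserves $F$ and has no fixed point in $F$. Thus $r_F$ exchanges each point of $F$ with its partner.
\end{lem}

\begin{proof}
Let $C \subseteq F$ be a $\sim$-class with at least two points, on the line $\Gamma$. By transitivity, all classes in $\Gamma$ have $|C|$ points. For $x \in \Gamma$ let $\delta(x)$ be the length of a shortest path from $C$ to $x$. Then $\delta$ is constant on $\sim$-classes.

Suppose $x$ and $y$ are partners on the same side of the set $C$, with $y$ further from $C$. A shortest path from $C$ to $y$ passes through a point $z$ with $d(x,z) \le s$. Then $\delta(z) \ge \delta(x) - \ell s = \delta(y) - \ell s$, so $d(z,y) \le \ell s^2$. Thus $d(x,y) \le R := s + \ell s^2$.

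Suppose there are infinitely many such pairs in $\Gamma$. Then for some $i \neq 0$ there are partners $x_n,g^ix_n$ in $\Gamma$ with $\delta(x_n) \rightarrow \infty$. For each $h \in G$ and all large $n$, the partners $hx_n$ and $hg^ix_n$ are again on the same side of $C$, so they are at distance at most $R$. A cluster point $x$ of $(x_n)$ then satisfies $x \approx g^ix$, which is impossible. We conclude that $|C|=2$, and that all but finitely many classes in $\Gamma$ have one point on each side of $C$.

Take $a \in G$ of infinite order. By Theorem~\ref{thm:sign} and minimality, after replacing $a$ by a conjugate, a point of $C$ has infinite $a$-orbit. The fibres $a^jF$ for $j \in \bZ$ are then distinct. Put $R' := \max\{s,|a|_g\}$ and let $\mc{F}$ be the finite set of fibres $wF$ with $|w| \le \ell R'$. Any point within distance $R'$ of a point of $F$ lies in a member of $\mc{F}$.

Only finitely many points of $\Gamma$ lie in members of $\mc{F}$, so any two points of $\Gamma$ that are far enough to the right are joined by a path avoiding these fibres. When $|j|$ is large, the class $a^jC$ has a point far to the right. We can therefore choose $n$ with $a^jF \not\in \mc{F}$ for all $|j| \ge n$, and a word, representing $w \in G$ say, that carries $a^nF$ to $a^{-n}F$ through fibres outside $\mc{F}$. Put $r_F := a^nwa^n$, so that $r_FF = F$.

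Let $z \in F$. The points $a^jz$ with $j \ge n$ are at distance greater than $|a|_g$ from $z$, so they all lie on one side of $z$; the same holds for $j \le -n$. By Theorem~\ref{thm:sign}, $a^nz$ and $a^{-n}z$ are on opposite sides of $z$. The path of our word from $a^nz$ stays at distance greater than $s$ from $z$, so it does not change sides. Hence $wa^nz \neq a^{-n}z$, that is, $r_Fz \neq z$.
\end{proof}

\subsection{A dihedral action on a cell}

\begin{lem}\label{lem:dihedral}
Suppose $G$ is not virtually abelian. Then there are a fibre $F$, a cell $U \supseteq F$ and elements $r,r',f \in G$ preserving $U$, such that:
\begin{enumerate}[(i)]
\item $r$ and $r'$ act on $U$ as involutions without fixed points, and $\grp{r,r'}$ is transitive on the intersection of $U$ with each line;
\item $rF=F$, we have $fx \in \{x,rx\}$ for all $x \in U$, and both possibilities occur for points of $F$.
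\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that points in the same fibre always have the same stabilizer. The fixed set of each $h \in G$ is then a clopen union of fibres. So there is $k$ such that the fixed sets of the elements of $B(\rho)$ are unions of cells of level $k$. Let $x$ and $y$ lie in the same cell of level $k$, and use the notation of \S\ref{sec:schreier} for $x$. The element $p_i\gamma(i,\sigma)p\inv_i \in B(\rho)$ fixes $p_ix$, so it also fixes $p_iy$. Hence $G_x \le G_y$, and by symmetry $G_x = G_y$. By Lemma~\ref{lem:finitely_many}, $G$ is virtually abelian, contrary to hypothesis.

So some $f \in G$ fixes one point of a fibre $F$ and moves another. Then $fF=F$, so $F$ contains partners. Put $r := r_F$. By Lemma~\ref{lem:reflection} we have $fx \in \{x,rx\}$ on $F$, and hence on a neighbourhood of $F$.

Say that a cell $V$ is \defbold{folded} by $h \in G$ if $h$ acts on $V$ as an involution without fixed points, and for each $x \in V$ the only other point of $V$ within distance $\max\{2s,|h|_g\}$ of $x$ is $hx$. By Lemma~\ref{lem:reflection} and compactness, if a fibre $F'$ contains partners, then all sufficiently deep cells containing $F'$ are folded by $r_{F'}$. Let $N_k$ be the closed set of points that are within distance $2s$ of another point of their cell of level $k$. Every point of $\bigcap_kN_k$ has a partner, so this intersection is covered by finitely many folded cells, and these cover $N_k$ for all large $k$. For large $k$, a cell of level $k$ that meets $N_k$ is thus contained in a cell folded by some $h$, and contains a pair $x,hx$. It is then itself folded by $h$.

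Fix $k$ so large that every cell of level $k$ meeting $N_k$ is folded, and that the cell $U \in \mc{P}_k$ containing $F$ is folded by $r$ and satisfies (ii).

A \defbold{tiling} of a cell $V$ is a partition of $V$ into pairs, each consisting of two points on a line with no point of $V$ between them. If $V$ is folded by $h$, then the $h$-orbits form a tiling. Let $\mc{M}$ be the tiling of $U$ by $r$-orbits. Cells of level $k$ have bounded gaps, so if $w\mc{M}$ were a tiling of $wU$ for all $w \in G$, we would have $x \approx rx$ for $x \in F$. Hence there are $w \in G$ and $\sigma \in S$ such that $w\mc{M}$ is a tiling of $U' := wU$, while $\sigma w\mc{M}$ is not a tiling of $\sigma U'$.

Now $\sigma$ must reverse the order of two points of $U'$, and it can do so only for points at distance less than $2s$. So $U'$ is folded by some $h$, and on $U'$ the generator $\sigma$ reverses order only within $h$-orbits. It follows that $\sigma$ sends the tiling by $h$-orbits to a tiling, so the tiling by $h$-orbits differs from $w\mc{M}$.

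The intersection of $U'$ with a line has exactly two tilings; they have no pair in common, and together they join each point to both its neighbours. The set of points of $U'$ where $h$ agrees with $wrw\inv$ is thus a proper clopen $g_{U'}$-invariant subset of $U'$, and so it is empty. Therefore $\grp{wrw\inv,h}$ is transitive on the intersection of $U'$ with each line, and we can take $r' := w\inv hw$.
\end{proof}

\subsection{Torsion with small support}

\begin{lem}\label{lem:small}
Suppose $G$ is not virtually abelian. Then there is a cell $U_1$ such that for every cell $W \subseteq U_1$, some element of $G$ preserves $U_1$ and acts on it as a nontrivial element of finite order with support in $W$.
\end{lem}

\begin{proof}
Take $F,U,r,r',f$ from Lemma~\ref{lem:dihedral}, with $U$ of level $k$. We calculate with restrictions to $U$. The infinite dihedral group $\grp{r,r'}$ acts freely, and $t := r'r$ satisfies $rtr = t\inv$. Let $A \subseteq U$ be the support of $f$ and let $A' := U \smallsetminus A$. These sets are clopen and $r$-invariant, and the involutions $f$ and $fr$ agree with $r$ on their respective supports $A$ and $A'$. Call a cell \defbold{pure} if it is contained in $A$ or in $A'$.

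For $j \ge k$ let $V^j_0$ be the cell of level $j$ containing $F$, and put $V^j_i := t^iV^j_0$. Then $rV^j_i = V^j_{-i}$. Since $\grp{r,t}$ is transitive on the cells of level $j$ in $U$, these cells are exactly the $V^j_i$ for $i \in \bZ/q_j\bZ$, where $q_j = |\mc{P}_j|/|\mc{P}_k|$. Here $q_j$ divides $q_{j+1}$ and $q_j \rightarrow \infty$. The cell $V^j_0$ is not pure. If $V^j_i$ is not pure, then the cell $fV^j_i$ meets both $V^j_i$ and $V^j_{-i}$, so $2i \equiv 0 \pmod{q_j}$.

Fix $j$, write $q := q_j$, and choose $J$ with $q_J > 4q$. Then $V^J_{-q}$ and $V^J_{2q}$ are pure. Exchanging $f$ with $fr$ if necessary, assume $V^J_{-q} \subseteq A'$. Put
\[
e := t^q(fr)t^{-q}, \qquad b_j := (fe)^2.
\]
The involution $e$ has support $t^qA'$, on which it agrees with $t^{2q}r$. Both $f$ and $e$ preserve each set $V^j_i \cup V^j_{-i}$, as does $t^q$. If $2i \not\equiv 0 \pmod q$, this set lies in $A$ or in $A'$, so one of $e$ and $f$ is trivial on it. Thus $b_j$ is supported on $V^j_0 \cup V^j_{q/2}$, where the second cell is omitted if $q$ is odd.

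Since $V^J_0 \subseteq t^qA'$, the element $e$ sends the impure cell $V^J_0$ to the pure cell $V^J_{2q}$. So $e$ does not preserve $A \cap V^j_0$, and does not commute with $f$ on $V^j_0$. In other words, $b_j$ is nontrivial on $V^j_0$.

\emph{Claim: $b_j$ has finite order on $U$.}

By Lemma~\ref{lem:locfin} it is enough to show that $\grp{f,e}$ has finite orbits on $U$. Each orbit of $Q := \grp{r,t^{2q}r}$ is a bi-infinite chain whose links are given alternately by $r$ and $t^{2q}r$, and the orbits of $\grp{f,e}$ are intervals in these chains. The interior points of such an interval lie in the clopen set $A \cap t^qA'$. If one interval is infinite, then by compactness there is $x \in U$ with $Qx \subseteq A \cap t^qA'$.

The cell $V$ of level $j$ containing $x$ also contains $t^{-q}x \in A'$, so it is impure: $V = V^j_0$ or $V = V^j_{q/2}$. Its stabilizer in $\grp{r,t}$ is $\grp{r,t^q} = Q \cup t^{-q}Q$. So the line of $x$ meets $V$ in $Qx \cup t^{-q}Qx$, where $Qx \subseteq A$ and $t^{-q}Qx \subseteq A'$. As lines are dense, $t^q$ exchanges $A \cap V$ with $A' \cap V$. There are more than four cells of level $J$ in $V$, so one of them is pure. They are permuted transitively by $\grp{t^q}$, so all of them are pure. This excludes $V = V^j_0$. If $V = V^j_{q/2}$, then
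\[
rV^J_{q/2} = V^J_{-q/2} = t^{-q}V^J_{q/2},
\]
which is impossible since $r$ preserves $A \cap V$ and $t^{-q}$ exchanges it with $A' \cap V$. This proves the claim.

It remains to deal with the second cell in the support. For $i \le j$, the cell $V^j_{q_j/2}$ lies in $V^i_0$ if $2q_i$ divides $q_j$, and is disjoint from $V^i_0$ otherwise. If the powers of $2$ dividing the $q_j$ are unbounded, put $U_1 := U$. If not, put $U_1 := V^{j_1}_0$, where $q_j/q_{j_1}$ is odd for all $j \ge j_1$. In either case, for every $i \ge k$ there is $j$ such that $b_j$ preserves $U_1$ and its restriction to $U_1$ is nontrivial, of finite order and supported in $V^i_0$. Every cell $W \subseteq U_1$ is the image of some $V^i_0 \subseteq U_1$ under a power of $t$ preserving $U_1$, so we finish by conjugating.
\end{proof}

The elements just constructed may have infinite order outside $U_1$. We remove this difficulty by taking commutators with a suitable subgroup.

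\begin{proof}[Proof of Theorem~\ref{thm:tree}]
With the standing assumptions of this section, suppose that $G$ is not virtually abelian, and take $U_1 \in \mc{P}_k$ from Lemma~\ref{lem:small}. Let $K$ be the kernel of the action of $G$ on $\mc{P}_k$. Choose $\mc{U} \subseteq \mc{P}_k$ minimal such that only finitely many elements of $K$ act trivially on all members of $\mc{U}$. Then $\mc{U}$ is nonempty, and after translating it we may assume $U_1 \in \mc{U}$. Let $M$ consist of the elements of $K$ acting trivially on the other members of $\mc{U}$. Then $M$ is an infinite normal subgroup of $K$ that acts on $U_1$ with finite kernel. So the group $\ol{M}$ that it induces on $U_1$ is infinite and has no infinite locally finite subgroup.

By Lemma~\ref{lem:locfin}, $\ol{M}$ has an infinite orbit. As $\sim$-classes are finite, some $m \in M$ moves a fibre in $U_1$, so there is a cell $W \subseteq U_1$ with $mW \cap W = \emptyset$. Apply Lemma~\ref{lem:small} to infinitely many pairwise disjoint cells in $W$. Infinitely many of the resulting elements, say $u_1,u_2,\dots$, lie in a single coset of $K$. Then the elements $v_n := u\inv_{2n-1}u_{2n}$ belong to $K$, and their restrictions to $U_1$ are nontrivial and of finite order, with pairwise disjoint supports in $W$.

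The commutators $(mv_nm\inv)v\inv_n$ belong to $M$. Since $mW \cap W = \emptyset$, their restrictions to $U_1$ are again nontrivial and of finite order, with pairwise disjoint supports. They generate an infinite locally finite subgroup of $\ol{M}$, which is a contradiction.
\end{proof}

\end{document}
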